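\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[body={17cm,21cm}]{geometry}
\usepackage{amssymb}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{definition}[equation]{Definition}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\A}{\mathbf A}
\newcommand{\p}{\mathfrak p}
\newcommand{\q}{\mathfrak q}

\begin{document}

\title{Strong approximation for affine cubic threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be an affine cubic threefold over $\Q$ which is smooth, also at infinity, and has a rational point at infinity. We prove that, off a finite set of places, rational points approximate every adelic point whose reductions avoid an explicit closed subset of dimension at most one. For a Zariski dense set of quaternary cubic forms $F$ this subset is empty, so that $F=n$ satisfies strong approximation off finitely many places. For cubic forms there is a version off the real place alone, which applies to sums of four cubes.
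\end{abstract}

\tableofcontents

\section{Introduction}

In small dimension, most varieties known to satisfy strong approximation owe this property to a group. After the theorem of Eichler, Kneser and Platonov on simply connected groups, Colliot-Th\'el\`ene and Xu \cite{CTX} and Borovoi and Demarche \cite{BD} treated homogeneous spaces, taking the Brauer--Manin obstruction into account. Cao and Xu \cite{CX} passed to groupic varieties, and Cao \cite{Cao} to varieties having an open orbit with connected stabilizer. Families of affine quadrics are studied in \cite{CTX1}. Much recent work concerns the removal of a subset of codimension two from a variety whose arithmetic is already understood; see \cite{CH}, \cite{WXZ} and, for projective cubic hypersurfaces, \cite{dP}.

One would like to remove a divisor, and to do without the group. The first test is a cubic equation. In many variables the circle method applies: Browning and Heath-Brown \cite{BHB} solve cubic equations in integers when the cubic part is non-singular in at least ten variables. In three variables, integral points are potentially dense (Beukers \cite{Be}, Hassett and Tschinkel \cite{HT}) and potentially not thin (Coccia \cite{Co}), but strong approximation over $\Z$ can fail off every finite set of primes, as it does for Markoff surfaces \cite{CTWX}. Four is the least number of variables for which the variety is log Fano. The best known example is the sum of four cubes, which by Demjanenko \cite{De} represents every integer $n\not\equiv\pm4 \pmod 9$. His explicit formulas do not allow one to prescribe the solution modulo a given integer.

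The methods for groups do not carry over. A smooth cubic threefold is irrational \cite{CG} and contains no quadric surface. If it contains a rational line it is fibred in conics, but the integral points of these conics are governed by class groups of varying quadratic orders, which one cannot control.

We use instead the sections by hyperplanes tangent at a rational point at infinity. Such sections are a classical source of solutions (see \cite{Mo}), and we move along conics by units as in \cite{Be} and \cite{HT}. The point is that each section carries a pencil of conics belonging to one fixed quadratic field. We prove strong approximation for these surfaces unconditionally, and then let the point of tangency vary. The primes which this requires are found by combining the method of Gupta and Murty \cite{GM} for Artin's conjecture (used for units in \cite{HM}) with the method of Iwaniec \cite{Iw} for shifted primes represented by a binary quadratic form. Our primes must lie in a non-abelian Chebotarev class, for which the level of distribution $1/2$ needed in \cite{Iw} is not known. We recover this level by averaging over $S$-units.

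For a finite set $S$ of places of $\Q$ containing $\infty$, we write $\A^S$ for the adeles without $S$-components and $\Z_S$ for the $S$-integers. The letters $p$ and $\ell$ denote primes. For a quadratic field $K$, we write $N$, $\Tr$ and a bar for the norm, trace and conjugation, and $K_v=K\otimes\Q_v$. A variety $X$ over $\Q$ satisfies \emph{strong approximation off $S$} if $X(\Q)$ is dense in $X(\A^S)$.

\begin{definition}\label{def}
Let $f\in\Q[x_1,\dots,x_4]$ be a cubic polynomial with cubic part $F$. Let $X\subset\mathbb A^4$ be the hypersurface $f=0$, let $X^c\subset\PP^4$ be its closure, and let $D=X^c\setminus X$ be the surface $F=0$. We call $X$ a \emph{regular cubic threefold} if $X^c$ and $D$ are smooth.

(1) For $P\in D$, let $\Pi_P$ be the tangent hyperplane of $X^c$ at $P$, and put $U_P=X\cap\Pi_P$.

(2) For $x\in X^c$, let $C_x$ be the scheme of those $P\in D$ with $x\in\Pi_P$. It is cut out on $D$ by the polar quadric of $x$. The point $x$ is \emph{good} if $C_x$ is a curve which has, over the residue field of $x$, a geometrically irreducible component of multiplicity one.

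(3) The \emph{exceptional set} $Z\subset X^c$ is the closure of the set of scheme points which are not good.
\end{definition}

We say that $x\in X(\Q_p)$ \emph{avoids $Z$} if its reduction in $\PP^4(\F_p)$ is not on the closure of $Z$ in $\PP^4_\Z$. Here is our main theorem.

\begin{thm}\label{main}
Let $X$ be a regular cubic threefold with $D(\Q)\neq\emptyset$. Then $\dim Z\leq1$, and there is a finite set $S$ of places such that the closure of $X(\Q)$ in $X(\A^S)$ contains every adelic point all of whose components avoid $Z$.
\end{thm}

For $p\notin S$ the theorem excludes $O(p)$ of the roughly $p^3$ points of $X(\F_p)$. Thus the closure of $X(\Z_S)$ in $\prod_{p\notin S}X(\Z_p)$ has positive measure for the natural probability measure, and this measure tends to $1$ as $S$ grows. In the following family nothing is excluded.

\begin{cor}\label{sylv}
For $(a_0,\dots,a_4)\in\Q^5$ outside a proper Zariski closed subset and for every $n\in\Q^\times$, the threefold
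$$a_1^2x_1^3+a_2^2x_2^3+a_3^2x_3^3+a_4^2x_4^3-a_0^2(x_1+x_2+x_3+x_4)^3=n$$
satisfies strong approximation off a finite set of places.
\end{cor}

By Sylvester's pentahedral theorem, these forms are Zariski dense in the moduli of quaternary cubic forms. For any cubic form, our method also works off $\infty$ alone (Theorem \ref{forms}). One consequence is the following refinement of Demjanenko's theorem, which is the case $m=1$.

\begin{cor}\label{cubes}
Let $n\neq0$ be an integer with $n\not\equiv\pm4\pmod9$, and let $m$ be a positive integer with no prime factor less than $67$. Let $a_1^3+\dots+a_4^3\equiv n\pmod m$, where every non-empty subsum of the four cubes is prime to $m$. Then $x_1^3+\dots+x_4^3=n$ has a solution in integers with $x_i\equiv a_i\pmod m$.
\end{cor}

These results fall short of a description of the closure by the Brauer--Manin obstruction. We cannot remove $Z$ in general, and the integers $n\equiv\pm4\pmod9$ are out of reach of tangent sections, for a $3$-adic reason given at the end of the paper.

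In \S\ref{geom} we study the surfaces $U_P$ and the curves $C_x$. In \S\ref{sieve} we prove the results on primes. In \S\ref{surf} we deduce strong approximation for the two types of surfaces which occur. Theorem \ref{main} is proved in \S\ref{pf}, and \S\ref{cf} treats cubic forms and the two corollaries.

\section{Preliminary on tangent sections}\label{geom}

In this section $X$ is a regular cubic threefold. We often use that the Gauss map of a smooth cubic hypersurface is finite in characteristic different from $3$. In particular its hyperplane sections have isolated singularities, and $U_P$ is geometrically integral.

Let $h$ be the Hessian determinant of $F$, and let $h^c$ be that of the cubic form defining $X^c$. A point $P\in D(\R)$ is \emph{hyperbolic} if $h(P)>0$.

Let $P\in D(\Q)$, and choose affine coordinates $(y,z,t)$ on $\Pi_P\cap\mathbb A^4$ so that the $t$-axis points to $P$. Then $U_P$ has an equation $t\,q(y,z)+c(y,z)=0$ with $\deg q\leq2$ and $\deg c\leq3$. The projective conic $q=0$ is given by the second fundamental form of $X^c$ at $P$, so it is smooth if and only if $h^c(P)\neq0$. The quadratic part of $q$ is the second fundamental form of $D$, and its discriminant is $h(P)$ modulo squares. The common zeros of $q$ and $c$ in the projective plane correspond to the lines of $X^c$ through $P$, and those at infinity to the lines of $D$.

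Suppose that $P$ lies on no line of $D$ and that $h(P)$ is not a square. Put $K=\Q(\sqrt{h(P)})$. Completing the square and scaling $t$, we obtain
\begin{equation}\label{U}
U_P:\quad t\,(N(\eta)-\kappa)+c(\eta)=0,
\end{equation}
where $\eta$ is a variable in $K$ and $\kappa\in\Q$. One has $\kappa\neq0$ if and only if $h^c(P)\neq0$. If $f=F-n$, then $\Pi_P$ passes through the origin and $\kappa=0$. Every cubic form on $K$ is the sum of a form $\Tr(\gamma\eta^3)$ and a multiple of $N(\eta)$, so in this case a linear change of $t$ gives
\begin{equation}\label{U0}
U_P:\quad t\,N(\eta)+\Tr(\gamma\eta^3)=n,\qquad\gamma\in K^\times .
\end{equation}

\begin{lem}\label{dich}
The divisor of $h$ on $D$ is reduced. If $h^c$ vanishes on $D$, then $f=F-n$ after a translation.
\end{lem}

\begin{proof}
The second fundamental form of $D$ vanishes only at the finitely many Eckardt points. At a point where it has rank one, we may write $F=y_0^2y_3+y_0(y_1^2+y_3l)+g$, with $l$ and $g$ forms in $y_1,y_2,y_3$. Locally $D$ is a graph $y_3=\phi(y_1,y_2)$, and $h$ is a unit times the Hessian of $\phi$. The linear term of the latter is $2\,\partial_2^2g(y_1,y_2,0)$. It is non-zero, since otherwise the plane section $y_3=0$ would contain a double line. This proves the first assertion.

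Let $F_2$ and $F_1$ be the quadratic and linear parts of $f$, let $H$ be the Hessian matrix of $F$, and put $w=\nabla F_2$. On $D$ we have $h^c=h\cdot(2F_1-w^tH^{-1}w)$. Suppose that this vanishes. At a generic point of the divisor of $h$, the matrix $H$ is congruent to a diagonal matrix with three units and one uniformizer. Since $w^tH^{-1}w$ is regular there, so is $H^{-1}w$. Thus $H^{-1}w$ is a vector of regular functions on $D$, hence a constant vector $b$. It follows that $F_2=\sum b_i\partial_iF$. After a translation $F_2=0$, and then $F_1=0$.
\end{proof}

\begin{prop}\label{dimZ}
Every point of $D$ is good, and $\dim Z\leq1$.
\end{prop}

\begin{proof}
Let $x\in D$. Over its residue field, put $x=(1:0:0:0)$ and $F=y_0^2g_1+y_0g_2+g_3$. Then $C_x$ is given by $F=2y_0g_1+g_2=0$. Its open part $g_1\neq0$ projects isomorphically onto the part $g_1\neq0$ of the plane quartic $B:g_2^2=4g_1g_3$. This quartic is the branch curve of the blow-up of $D$ at $x$, a weak del Pezzo surface of degree two whose $(-2)$-curves are the pairwise disjoint strict transforms of the lines through $x$. So the singularities of $B$ are nodes, one for each such line. If $x$ is not an Eckardt point, there are at most two nodes and $B$ is geometrically integral. If $x$ is an Eckardt point, $B$ is the union of the line $g_1=0$ and a smooth cubic. In both cases $x$ is good. In the first case, $C_x$ has a geometric component of multiplicity one and degree at least $4$.

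Let $Y\subset X^c$ be an integral closed subset of dimension at least two. Then $Y\cap D$ contains a point which is not an Eckardt point. By specialization, the curve attached to the generic point of $Y$ has a geometric component of multiplicity one and degree at least $4$. As the curve has degree $6$, this component is unique, hence defined over $\Q(Y)$. So the generic point of $Y$ is good, and then so are all points of a dense open subset of $Y$. Therefore $Y$ is not a component of $Z$.
\end{proof}

\begin{lem}\label{local}
For all sufficiently large $p$ the following hold.

(1) For every $P\in D(\Q_p)$, the surface $U_P$ has a smooth point in $\Z_p^4$.

(2) If $x\in X(\Q_p)$ avoids $Z$, then $x$ is a smooth point of $U_P$ for some $P\in D(\Q_p)$.
\end{lem}

\begin{proof}
(1) Let $p>3$ be a prime of good reduction for $X^c$ and $D$. The reduction of $U_P$ is a geometrically integral affine cubic surface. By the Lang--Weil estimate it has a smooth $\F_p$-point once $p$ exceeds an absolute constant, and Hensel's lemma lifts this point.

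(2) Stratify $X^c\setminus Z$ so that, over each stratum, the family $(C_x)$ has an open subscheme which is smooth with geometrically irreducible fibres of dimension one. Spreading out and applying the Lang--Weil estimate, we find a smooth $\F_p$-point on the reduction of $C_x$. It lifts to infinitely many $P\in C_x(\Q_p)$. For all but finitely many of these, $\Pi_P$ is not tangent to $X^c$ at $x$.
\end{proof}

We need the following consequence of the main theorem of Swinnerton-Dyer \cite{SD}.

\begin{thm}\label{sd}
If $D(\Q)\neq\emptyset$, there are a finite set $S_0$ of places containing $\infty$ and a non-empty open and closed subset $\Omega$ of $\prod_{v\in S_0}D(\Q_v)$ such that the adelic closure of $D(\Q)$ is $\Omega\times\prod_{v\notin S_0}D(\Q_v)$.
\end{thm}

\begin{lem}\label{real}
Suppose that $D(\Q)\neq\emptyset$, and let $D^\circ$ be a dense Zariski open subset of $D$. The projection of $\Omega$ to $D(\R)$ contains a hyperbolic point of $D^\circ(\R)$ which lies on a real line of $X^c$.
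\end{lem}

\begin{proof}
One of the $27$ lines of $D$, say $l$, is real. The projection of $\Omega$ is a non-empty union of components of $D(\R)$. If $D(\R)$ is disconnected, it consists of the component of $l(\R)$ and a sphere, and a line through two rational points of the sphere meets the other component in a rational point. So the projection contains the component of $l(\R)$.

Along $l(\R)$ the second fundamental form is isotropic. It is degenerate only where the restriction of the Gauss map to $l$ ramifies. Hence $l(\R)$ contains a hyperbolic point $P_0$.

The Fano scheme $\Phi$ of lines on $X^c$ is a smooth geometrically irreducible surface \cite{CG}. Since $l$ has normal bundle $\mathcal O(-1)$ in $D$, the tangent space of $\Phi$ at $l$ maps isomorphically to $H^0(l,\mathcal O(D))$. Therefore the real lines near $l$ which meet $D$ in a single point close to $P_0$ form a non-empty open subset of $\Phi(\R)$. This subset is Zariski dense. Since every point of $D$ is on a line of $X^c$, it contains a line meeting $D^\circ$.
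\end{proof}

\section{Two results on shifted primes}\label{sieve}

Let $M$ be a multiple of $12$, and let $L/\Q$ be a finite Galois extension which contains $\mu_M$ and is unramified at the primes not dividing $M$. Let $\sigma\in\Gal(L/\Q)$ lie in an abelian subgroup of index at most $1440$. Let $\mathcal P$ be the set of primes $p\nmid M$ with Frobenius conjugate to $\sigma$, and put $\mathcal P_x=\mathcal P\cap(x,2x]$. We assume that
\begin{equation}\label{gcd}
\gcd(p-1,M)=2\qquad\text{for }p\in\mathcal P.
\end{equation}
Let $K\subset L$ be a quadratic field fixed by $\sigma$, and let $\Gamma\subset K^\times$ be a finitely generated subgroup. We call $p\in\mathcal P$ a \emph{$\Gamma$-prime} if, modulo each of the two primes of $K$ above $p$, the reduction of $\Gamma$ is defined and contains $\F_p^{\times2}$.

\begin{prop}\label{primes}
There is an absolute constant $r$ such that the following hold whenever $\Gamma$ has rank at least $r$.

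(1) There are infinitely many $\Gamma$-primes.

(2) Suppose that $[L:\Q(\mu_M)]\leq1440$. Let $a,b\in\Z[1/M]^\times$, and let $\mathcal U$ be the monoid generated by $r$ multiplicatively independent positive integers in $\Z[1/M]^\times$. Suppose that for all $u\in\mathcal U$ and $p\in\mathcal P$ the number $a+bup$ lies in $N(K_v^\times)$ for $v=\infty$ and for every prime $v\mid M$. Then there are $u\in\mathcal U$ and a $\Gamma$-prime $p$ such that no prime $\ell\nmid M$ inert in $K$ divides $a+bup$.
\end{prop}

It is essential that $r$ does not depend on $M$, because in the application $r$ bounds the size of $S$ while $M$ encodes the approximation conditions. Besides the large sieve and the upper bound sieve, we use the following four results.

\smallskip
(A) (Murty and Murty \cite{MM}.) For every $A>0$,
$$\sum_{d\leq x^{1/1440},\ (d,M)=1}\tau(d)\max_{(e,d)=1}\Big|\#\{p\in\mathcal P_x:p\equiv e\bmod d\}-\frac{\#\mathcal P_x}{\varphi(d)}\Big|\ll\frac{x}{(\log x)^A}.$$
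The theorem allows any level below $1/\max(2,j-2)$, where $j$ is the index of an abelian subgroup containing $\sigma$. The divisor function $\tau$ is inserted by Cauchy's inequality.

(B) (Fundamental lemma, \cite[Chapter 6]{FI}.) There are upper and lower bound sieve weights $\lambda^\pm_d$, bounded by $1$, of level $z^s$ for the primes $\ell<z$ not dividing $M$, such that
$$\sum_d\lambda_d^\pm g(d)=(1+O(e^{-s}))\prod_\ell(1-g(\ell))$$
for all multiplicative $g$ with $0\leq g(\ell)\leq2/(\ell-1)$. Here $s$ is large and the implied constant is absolute.

(C) (Semi-linear sieve, \cite[Chapters 11 and 14]{FI}.) Let $Q=y^t$ with $1<t\leq2$ fixed and $y$ large. For any set of primes $\ell<y$ inert in $K$ and not dividing $M$, there are sieve weights $\rho_q^\pm$, bounded by $1$, of level $Q$ with
$$\sum_q\frac{\rho_q^+}{\varphi(q)}\ll V',\qquad\sum_q\frac{\rho_q^-}{\varphi(q)}\gg\sqrt{t-1}\;V',\qquad V'=\prod_\ell\Big(1-\frac1{\ell-1}\Big),$$
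the implied constants being absolute.

(D) (Gupta and Murty \cite{GM}; see also \cite{HM}.) If $\Gamma$ has rank at least $r$, there are $O(Y^{1+1/r})$ primes of $K$ modulo which $\Gamma$ has at most $Y$ elements.

\begin{proof}[Proof of Proposition \ref{primes}]
We shall take a small absolute constant $\varepsilon<1/1440$ and then a large absolute constant $s$. Put
$$\delta=\frac{\varepsilon}{3s},\qquad z=x^\delta,\qquad y=x^{1/2-\varepsilon},\qquad Q=x^{1/2-\varepsilon/2},$$
and let $r\geq\max(14,1/\delta)$. The number $x$ is large in terms of all the data. In this proof $\ell$ runs over primes not dividing $M$.

Call $p\in\mathcal P_x$ \emph{rough} if no $\ell<z$ divides $p-1$. By (\ref{gcd}), all prime factors of $(p-1)/2$ are then at least $z$. If such a $p$ is not a $\Gamma$-prime, one reduction of $\Gamma$ has at most $2x/z$ elements. By (D) there are $O(x^{1-\delta^2})$ such $p$. By (A) and (B) there are $\gg x/(\log x)^2$ rough primes. This proves (1).

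For (2), write $n=a+bup$. It suffices to find $u\in\mathcal U$ with $u\leq z$, and $\gg x/(\log x)^{5/2}$ rough primes $p$ for which no inert $\ell$ divides $n$. Let $\mathcal E=\mathcal E(u)$ be the set of $\ell<z$ dividing $a+bu$. For $\ell\in\mathcal E$ the conditions $\ell\mid p-1$ and $\ell\mid n$ are equivalent, and for the other $\ell<z$ they exclude each other.

For $\ell<z$ consider the condition: $\ell\mid p-1$, or $\ell$ is inert and $\ell\mid n$. Let $\theta^\pm_u(p)$ be the sum of $\lambda_d^\pm$ over those $d$ all of whose prime factors satisfy this condition. Let $\rho^\pm$ be the weights of (C) for the inert primes in $[z,y)$.

\smallskip
\emph{Step 1: choice of $u$.} For any choice of signs, put
$$E(u)=\sum_{p\in\mathcal P_x}\theta_u(p)\sum_q\rho_q\Big(1_{q\mid n}-\frac1{\varphi(q)}\Big).$$
Let $J\asymp(\log x)^r$ be the number of $u\leq z$ in $\mathcal U$. We claim that
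\begin{equation}\label{avg}
\sum_{u\leq z}|E(u)|\ll J^{1/2}x(\log x)^3 .
\end{equation}
By the remark on $\mathcal E$,
$$\theta_u(p)=\sum_{d_1,d_2}\lambda_{d_1d_2}\,e(d_1,u)\,1_{d_1\mid p-1}\,1_{d_2\mid n},$$
where $d_2$ is composed of inert primes, and $e(d_1,u)$ is $0$ if an inert prime of $\mathcal E(u)$ divides $d_1$ and $1$ otherwise. Fix $d_1$ and put $\beta_u=e(d_1,u)\sgn E(u)$. We have
$$1_{d_2\mid n}\Big(1_{q\mid n}-\frac1{\varphi(q)}\Big)=\frac1{\varphi(d_2q)}\sum_\psi\psi(-bup/a),$$
where $\psi$ runs over the characters modulo $d_2q$ with non-trivial component modulo $q$. Both $u$ and $p$ are prime to $d_2q$, so we may pass to primitive characters. Their conductors $k$ are prime to $d_1$ and satisfy $z\leq k\leq z^sQ$. Thus the contribution of $d_1$ to (\ref{avg}) is
$$\ll\log x\sum_{\substack{z\leq k\leq z^sQ\\(k,d_1)=1}}\frac1{\varphi(k)}\sideset{}{^*}\sum_{\psi\bmod k}\Big|\sum_{u\leq z}\beta_u\psi(u)\Big|\,\Big|\sum_{\substack{p\in\mathcal P_x\\p\equiv1\bmod d_1}}\psi(p)\Big|.$$
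For moduli prime to $d_1$, the large sieve treats the last sum as a sum of length $O(x/d_1)$. By Cauchy's inequality, the terms with $k_0\leq k<2k_0$ therefore add up to
$$\ll k_0^{-1}\big((k_0^2+z)J\big)^{1/2}\big((k_0^2+x/d_1)\,x/d_1\big)^{1/2}\ll J^{1/2}x/d_1,$$
because $z\leq k_0$ and $k_0^2d_1\leq z^{3s}Q^2=x$. Summing over dyadic $k_0$ and over $d_1$ gives (\ref{avg}).

Since $r\geq14$, we can fix $u\leq z$ with $E(u)\ll x/(\log x)^4$ for all four choices of signs.

\smallskip
\emph{Step 2: a lower bound.} Let $V(w)=\prod_{\ell<w}(1-1/\ell)$, and let $V_+(w)$ and $V_-(w)$ be the subproducts over split and inert primes. Put
$$\mathcal M=\frac xM\,V(x)V(z)V_-(x)\prod_{\ell\in\mathcal E\text{ inert}}\Big(1+\frac1\ell\Big).$$
Then $\mathcal M\gg x/(\log x)^{5/2}$. In the rest of the proof, all implied constants are absolute and independent of $\varepsilon$ and $s$.

Let $\mathcal N$ be the number of rough $p\in\mathcal P_x$ such that no inert $\ell<y$ divides $n$. Put $\Theta^\pm=\sum_p\theta_u^\pm(p)$ and $R^\pm=\sum_q\rho_q^\pm/\varphi(q)$. The vector sieve inequality of Br\"udern and Fouvry \cite{BF} and Step 1 give
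$$\mathcal N\geq\Theta^+R^--(\Theta^+-\Theta^-)R^++o(\mathcal M).$$
By (A) and (B) we have $\Theta^\pm=(1+O(e^{-s}))\,\#\mathcal P_x\prod_{\ell<z}(1-g(\ell))$, where $g(\ell)=2/(\ell-1)$ for inert $\ell\notin\mathcal E$ and $g(\ell)=1/(\ell-1)$ otherwise. The bound on $[L:\Q(\mu_M)]$ gives $\#\mathcal P_x\gg xV(x)/M$. Also $V'\gg V_-(x)/V_-(z)$ and $\log Q/\log y\geq1+\varepsilon$. So if $s$ is large enough in terms of $\varepsilon$, then (C) yields
\begin{equation}\label{lower}
\mathcal N\gg\varepsilon^{1/2}\mathcal M .
\end{equation}

\emph{Step 3: two large inert factors.} By the hypothesis and Hilbert reciprocity, the number of inert $\ell$ dividing $n$, counted with multiplicity, is even. Suppose that $p$ is counted by $\mathcal N$ and that this number is not zero. Then the prime-to-$M$ part of $|n|$ is $n'q_1q_2$, where $q_1,q_2\geq y$ are primes, $q_1\leq x^{1/2+\varepsilon}$, and $n'<x^{3\varepsilon}$ is composed of split primes. Since $p$ is rough, no prime of $\mathcal E$ divides $n'$.

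Fix $n'$ and $q_1$. Then $p$ lies in one class modulo $Mn'q_1$, and $x/(Mn'q_1)\geq x^{1/3}$. For each $\ell<x^{1/20}$ not dividing $n'$, it avoids the classes $0$ and $-a/(bu)$ modulo $\ell$, and also the class $1$ if $\ell<z$. These classes are distinct, except that the last two coincide for $\ell\in\mathcal E$. By the upper bound sieve, the number of such $p$ is
$$\ll\frac{x}{Mn'q_1}V(x)^2V(z)\prod_{\ell\in\mathcal E}\Big(1+\frac1\ell\Big)\prod_{\ell\mid n'}\Big(1-\frac3\ell\Big)^{-1}.$$
Now $\sum1/q_1\ll\varepsilon$, and
$$\sum_{n'}\frac1{n'}\prod_{\ell\mid n'}\Big(1-\frac3\ell\Big)^{-1}\ll V_+(x^{3\varepsilon})^{-1}\prod_{\ell\in\mathcal E\text{ split}}\Big(1+\frac1\ell\Big)^{-1}.$$
Since $V_+(x)/V_+(x^{3\varepsilon})$ tends to $(3\varepsilon)^{1/2}$, the total is $\ll\varepsilon^{3/2}\mathcal M$. For a small absolute $\varepsilon$, this is less than half of the lower bound (\ref{lower}). This proves (2).
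\end{proof}

\section{Strong approximation for tangent sections}\label{surf}

In this section $K$ is a real quadratic field of discriminant $\Delta$, and $r$ is the constant of Proposition \ref{primes}. We begin with the surface (\ref{U0}). Although $K$ has only one independent unit, auxiliary primes dividing $\eta$ can play the part of units.

\begin{prop}\label{hom}
Let $\gamma\in K^\times$ and $n\in\Q^\times$. The surface $tN(\eta)+\Tr(\gamma\eta^3)=n$ satisfies strong approximation off $\infty$.
\end{prop}

\begin{proof}
Let $T$ be a finite set of primes outside which $6\Delta$, $n$ and $\gamma$ are units. For $v\in T$, let $\eta_v\in K_v^\times$ with $\Tr(\gamma\eta_v^3)\neq0$, and let $W_v$ be a small compact open subgroup of $K_v^\times$. Since the surface is smooth, it suffices to find $\eta\in K$ which lies in $\eta_vW_v$ for $v\in T$, such that $\eta$ and $t=(n-\Tr(\gamma\eta^3))/N(\eta)$ are integral outside $T$. Note that $t$ is integral at a split prime $p=\p\bar\p$ outside $T$ provided that, for some $e\geq0$,
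\begin{equation}\label{cond}
v_\p(\eta)=0,\qquad v_{\bar\p}(\eta)=e,\qquad\gamma\eta^3\equiv n\pmod{\p^e}.
\end{equation}

Consider the Hilbert symbol
$$B_v(\eta)=\big(\Tr(\xi)/n,\,-\Delta N(\xi)\big)_v,\qquad\xi=\gamma\eta^3 .$$
Put $M_0=4\Delta\prod_{v\in T}v$. We may assume that $B_v$ is constant on $\eta_vW_v$ and that $N(W_v)\subset1+M_0\Z_v$. Choose $\eta_\infty\in K_\infty^\times$ with $N(\gamma\eta_\infty^3)>0$. Changing its sign changes $B_\infty$, so we can arrange that
\begin{equation}\label{bm}
\prod_{v\in T\cup\{\infty\}}B_v(\eta_v)=1 .
\end{equation}

For all $\eta\in K$ lying in every $\eta_vW_v$, the prime-to-$T$ part of $|N(\eta)|$ lies in one class $\nu$ modulo $M_0$, once $\eta$ has the signs of $\eta_\infty$. The character of $K$ is trivial on $\nu$ and on $-1$. Hence there are distinct split primes $p_1,\dots,p_r\notin T$, all congruent to $2$ modulo $3$, and $a_i\in\{0,1\}$ with $\prod p_i^{a_i}\equiv-\nu\pmod{M_0}$. Indeed one uses one prime in the class $-\nu$, or two primes in the classes $\nu$ and $-1$. Write $p_i=\p_i\bar\p_i$, and let $\beta_i$ be the cube root of $n/\gamma$ in $K_{\p_i}$.

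Let $\epsilon$ be a unit of $K$ of infinite order which lies in every $W_v$ and is congruent to $1$ modulo every $p_i$. Put $e_i=v_{\p_i}(\epsilon-1)$. Let $\pi_i$ generate a positive power of $\bar\p_i$, lie in every $W_v$, and be congruent to $1$ modulo every $\p_j^{e_j}$. The group $\Gamma=\langle\pi_1,\dots,\pi_r\rangle$ has rank $r$.

Impose the following open conditions on $\eta_0\in K^\times$. It has the signs of $\eta_\infty$ and lies in every $\eta_vW_v$. It satisfies $\eta_0\equiv\beta_i\pmod{\p_i^{e_i}}$ and $v_{\bar\p_i}(\eta_0)=a_i$. Its leading coefficient at $\bar\p_i$ is such that the part of $|N(\eta_0)|$ prime to $M_0p_1\cdots p_r$ is congruent to $-1$ modulo $p_i$. Let $M$ be a high power of $M_0p_1\cdots p_r$. There is then a narrow ray class modulo $M$, every ideal of which is the prime-to-$M$ part of such an $\eta_0$. The norms of these ideals are congruent to $-1$ modulo $M_0p_1\cdots p_r$.

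Apply Proposition \ref{primes}(1) to the narrow ray class field modulo $M$ and the Artin symbol of this class. We obtain a $\Gamma$-prime $q=\q\bar\q$ and an element $\eta_0$ as above whose prime-to-$M$ part is $\bar\q$.

We claim that $\gamma\eta_0^3/n$ is a square modulo $\q$. Let $\ell\notin T$ and $\xi=\gamma\eta_0^3$. If $\eta_0$ is a unit at $\ell$, then $-\Delta N(\xi)$ is a unit, and it is a square when $\ell\mid\Tr(\xi)$. If $\ell=p_i$ with $a_i=1$, then $\Tr(\xi)\equiv n\pmod\ell$. In both cases $B_\ell(\eta_0)=1$. By (\ref{bm}) and reciprocity, $B_q(\eta_0)=1$. As $v_q(N(\xi))=3$ and $\Tr(\xi)\equiv\xi\pmod\q$, the claim follows.

Since $3\nmid q-1$ and $q$ is a $\Gamma$-prime, there are $j_i\geq0$ such that $\eta_1=\eta_0\prod\pi_i^{j_i}$ satisfies (\ref{cond}) at $q$. We still have $\eta_1\equiv\beta_i\pmod{\p_i^{e_i}}$. The $p_i$ are distinct odd primes not dividing $q-1$, so the powers of $\epsilon^{q-1}$ are dense in $\prod_i(1+\p_i^{e_i}O_{\p_i})$. Multiplying $\eta_1$ by such a power, we obtain (\ref{cond}) at every $p_i$ as well. The resulting element is a unit at all other primes outside $T$.
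\end{proof}

For the surface (\ref{U}) with $\kappa\neq0$ there is a further difficulty: the conic $N(\eta)=\kappa+m$ has no rational point for most values of $m$. This is where Proposition \ref{primes}(2) is needed.

\begin{prop}\label{inhom}
Let $U$ be a geometrically integral surface $t(N(\eta)-\kappa)+c(\eta)=0$ with $\kappa\in\Q^\times$. Suppose that $N(\eta)-\kappa$ and $c(\eta)$ have a common zero $\eta_*$ over a number field $E$ of degree at most $6$ with a real place. Let $\Sigma$ be a finite set of primes greater than $3$ such that

(i) at least $r$ primes of $\Sigma$ split in $K$;

(ii) $\kappa\in N(K_\ell^\times)$ for all $\ell\in\Sigma$;

(iii) $\Q$ is the only subfield of $E$ in which all primes of $\Sigma$ split completely.

\noindent Then the closure of $U(\Q)$ in $U(\A^{\Sigma\cup\{\infty\}})$ contains every adelic point whose components are smooth points of $U$.
\end{prop}

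\begin{proof}
Let $L_0$ be the Galois closure of $EK$. It has degree at most $1440$. Let $T$ be a finite set of primes, disjoint from $\Sigma$ and containing $2$ and $3$, such that outside $\Sigma\cup T$ the field $L_0$ is unramified, $\kappa$ is a unit, and $c$ and $\eta_*$ are integral. For $v\in T$, let $\mathcal O_v$ be an open neighbourhood of a point $\eta_v\in K_v$ with $N(\eta_v)\neq0,\kappa$. It suffices to find $\eta\in K$ lying in every $\mathcal O_v$ such that $\eta$ and $c(\eta)/(N(\eta)-\kappa)$ are integral outside $\Sigma\cup T$. We shall have $N(\eta)-\kappa=m_0up$, with $u$ a $\Sigma$-unit and $p$ a prime.

\smallskip
\emph{Step 1: the number $m_0$.} Put $m_v=N(\eta_v)-\kappa$. We look for
$$m_0=\sgn(\kappa)\,w\,p_0\prod_{v\in T}|m_v|_v^{-1}$$
with $-m_0$ very close to $m_v$ for $v\in T$. Here $w$ is a product of powers of the primes $\ell\in\Sigma$, with exponents so large that $\kappa+m_0\Z_\ell\subset N(K_\ell^\times)$, and $p_0\notin\Sigma\cup T$ is a prime lying under a prime of $E$ of degree one. The requirement is a congruence $wp_0\equiv\nu\pmod{M'}$ with $M'$ supported on $T$. By (iii), the primes of $\Sigma$ generate the Galois group of $E\cap\Q(\mu_{M'})$ over $\Q$. So we can choose $w$ such that $\nu/w$ is trivial on this field, and Chebotarev's theorem over $E$ provides $p_0$.

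After moving $\eta_v$ slightly, we have $N(\eta_v)=\kappa-m_0\neq0$ for all $v\in T$. The reduction of $\eta_*$ modulo $p_0$ lifts to an integral point $\eta_{p_0}$ of the same conic, and $c/(N-\kappa)$ is integral on a neighbourhood $\mathcal O_{p_0}$ of it consisting of integral points. We add $p_0$ to $T$. Now $\kappa m_0$ is a positive $(\Sigma\cup T)$-unit.

\smallskip
\emph{Step 2: auxiliary primes.} Let $G$ be the norm one torus of $K$. Choose compact open subgroups $W_v\subset G(\Q_v)$ for $v\in T$, and a multiple $M_0$ of $12$ whose set of prime factors is $T$, with the following property. For $m\in-m_0(1+M_0\Z_v)$, one has $\kappa+m\neq0$, and the conic $N(\eta)=\kappa+m$ has a $\Q_v$-point whose $W_v$-orbit lies in $\mathcal O_v$. For primes $v\notin T$, let $W_v$ be the group of units of norm one. The group
$$\mathcal C=G(\A^{\{\infty\}})\Big/G(\Q)\prod_vW_v$$
is finite. By Hilbert's Theorem 90 it is a quotient of a ray class group of $K$, through $\alpha\mapsto\alpha/\bar\alpha$. So we may represent each $k\in\mathcal C$ by a split prime $\p_k$, over distinct primes $p_k\notin\Sigma\cup T$.

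Choose also a prime element $\pi$ of $K$ with $N(\pi)=-p_*$, where $p_*$ is a further prime. We take $\pi$ so close to $1$ at $\Sigma\cup T$ that $-p_*$ is a square at these places and $\omega=\pi/\bar\pi$ lies in $W_v$ for $v\in T$. Let $M_1$ be the product of $p_*$ and the $p_k$. As $\kappa+m_0\neq0$, we may assume that $\kappa+m_0$ is prime to $M_1$.

\smallskip
\emph{Step 3: the conic.} Put $M_2=M_0\prod_{\ell\in\Sigma}\ell$, $M=M_1M_2$ and $L=L_0(\mu_M)$. Let $\sigma$ act on $L_0(\mu_{M_2})$ as a complex conjugation fixing $EK$, and on $\mu_{M_1}$ as the class of $-\kappa/m_0$. These conditions are compatible, by ramification. The subgroup $\Gal(L/L_0)$ is central, so together with $\sigma$ it generates an abelian subgroup of index at most $1440$. Condition (\ref{gcd}) holds, because $p\equiv-1\pmod{M_2}$ and $\kappa+m_0$ is prime to $M_1$.

Let $\Gamma$ be the group of $\Sigma$-units of norm one which lie in $W_v$ for all $v\in T$. By (i) its rank is at least $r$. Let $\mathcal U$ be generated by powers, congruent to $1$ modulo $M_0M_1$, of $r$ distinct primes of $\Sigma$. By Steps 1 and 2, and since $K$ splits at $\infty$ and at the factors of $M_1$, Proposition \ref{primes}(2) applies with $a=\kappa$ and $b=m_0$. We obtain $u\in\mathcal U$ and a $\Gamma$-prime $p$ such that the conic
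$$Y:\quad N(\eta)=\kappa+m_0up$$
has points everywhere locally, and integral points at all primes outside $\Sigma\cup T$. By the Hasse principle, $Y$ is a trivial torsor under $G$.

Take a finite adelic point of $Y$ whose $W_v$-orbit is in $\mathcal O_v$ for $v\in T$ and which is integral outside $\Sigma\cup T$. Since $M_1$ divides $\kappa+m_0up$, we may take it to be divisible by $\bar\pi$ and by every $\bar\p_k$. Multiplying its component at $p_k$ by an element of $G(\Q_{p_k})$ with divisor $\p_k\bar\p_k^{-1}$ keeps it integral, and multiplies its class in $\mathcal C$ by $k$. For a suitable $k$ the class becomes trivial. We thus find $\eta_0\in Y(\Q)$ such that all points of $\Gamma\eta_0\cup\Gamma\omega\eta_0$ lie in every $\mathcal O_v$ and are integral outside $\Sigma\cup T$.

\smallskip
\emph{Step 4: the prime $p$.} The element $\omega=\pi^2/(-p_*)$ is not a square in $G(\F_p)\cong\F_p^\times$. Indeed $p_*\equiv3\pmod4$ and $p\equiv-\kappa/m_0\pmod{p_*}$, so
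$$\Big(\frac{-p_*}p\Big)=\Big(\frac p{p_*}\Big)=(-\kappa m_0,-p_*)_{p_*}=(-\kappa m_0,-p_*)_\infty=-1$$
by reciprocity. Since $p$ is a $\Gamma$-prime, the set $\Gamma\eta_0\cup\Gamma\omega\eta_0$ maps onto $Y(\F_p)$. As $\sigma$ fixes $E$, the point $\eta_*$ reduces to a point of $Y(\F_p)$. Choose $\eta$ in our set with this reduction. Then $p\mid c(\eta)$, and $c(\eta)/(m_0up)$ is integral outside $\Sigma\cup T$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{pf}

The bound $\dim Z\leq1$ is Proposition \ref{dimZ}. By Lemma \ref{dich} we may assume that we are in one of two cases: (I) $h^c$ does not vanish identically on $D$; (II) $f=F-n$.

We first choose $S$, independently of the point to be approximated. Take $S_0$ as in Theorem \ref{sd}, containing $2$, $3$ and the primes excluded in Lemma \ref{local}. Let $D^\circ\subset D$ be a dense open subset which meets neither the lines of $D$ nor the curve $h=0$. In case (I), we shrink it so that $h^c$ does not vanish on it and the lines of $X^c$ through its points form a finite \'etale cover of it, of degree at most $6$. By Lemma \ref{dich}, the double cover of $D^\circ$ defined by $\sqrt h$ is connected. Let $\widetilde D\to D^\circ$ be a connected finite \'etale Galois cover, with group $\mathfrak G$, which splits the double cover and, in case (I), the cover of lines.

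By Chebotarev's theorem for schemes \cite[Chapter 9]{Se}, there are a finite set $\Sigma$ of primes of good reduction for all these data, disjoint from $S_0$, and integral points $P_\ell\in D^\circ(\Z_\ell)$ for $\ell\in\Sigma$, with the following property. Every conjugacy class of $\mathfrak G$ is the Frobenius class of some $P_\ell$, and the trivial class occurs at least $r$ times. Put $S=S_0\cup\Sigma$. By Lemma \ref{real}, fix $(P_v)_{v\in S_0}\in\Omega$ with $P_\infty\in D^\circ(\R)$ hyperbolic and on a real line of $X^c$.

Let $(x_p)\in X(\A^S)$ avoid $Z$ at every $p\notin S$. Let $T$ be a finite set of primes outside $S$ containing those for which $x_p\notin\Z_p^4$. We must find a rational point which is close to $x_p$ for $p\in T$ and integral outside $S\cup T$. By Lemma \ref{local}(2), for $p\in T$ there is $P_p\in D(\Q_p)$ such that $x_p$ is a smooth point of $U_{P_p}$. By Theorem \ref{sd}, there is $P\in D^\circ(\Q)$ very close to $P_v$ for all $v\in S\cup T$.

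By the implicit function theorem, $U_P$ has a smooth $\Q_p$-point close to $x_p$ for $p\in T$. By Lemma \ref{local}(1), it has a smooth point in $\Z_p^4$ for every $p\notin S\cup T$. It also has smooth points at the finite places of $S_0$, being rational. It remains to approximate the resulting adelic point on the closed subvariety $U_P$ of $X$.

The Galois group of the fibre of $\widetilde D$ at $P$ meets every conjugacy class of $\mathfrak G$, so it equals $\mathfrak G$. Thus the fibre is the spectrum of a field, and all primes of $\Sigma$ split completely in no subfield of it other than $\Q$. In particular $K=\Q(\sqrt{h(P)})$ is a quadratic field. It is real, and at least $r$ primes of $\Sigma$ split in it.

In case (II), the surface $U_P$ has the form (\ref{U0}), and Proposition \ref{hom} applies.

In case (I), it has the form (\ref{U}) with $\kappa\neq0$. Since the cover of lines is \'etale and $P$ is close to $P_\infty$, a real line of $X^c$ passes through $P$. It gives a common zero $\eta_*$ over a field $E$ of degree at most $6$ with a real place, and we have just checked conditions (i) and (iii) of Proposition \ref{inhom}. For $\ell\in\Sigma$, the projective conic given by the second fundamental form of $X^c$ at $P$ has good reduction, hence a $\Q_\ell$-point. This is condition (ii). So Proposition \ref{inhom} applies, and the theorem follows. \qed

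\section{Cubic forms}\label{cf}

In this section $F$ is a non-singular quaternary cubic form, $n\in\Q^\times$, and $X$ is given by $F=n$. Here no finite place needs to be omitted.

\begin{thm}\label{forms}
Let $(x_p)\in X(\A^{\{\infty\}})$. Suppose that there is a point $(P_v)$ in the adelic closure of $D(\Q)$ such that $P_\infty$ is hyperbolic and $x_p\in\Pi_{P_p}$ for all $p$. Then $(x_p)$ lies in the closure of $X(\Q)$.
\end{thm}

\begin{proof}
By Euler's identity every $U_P$ is smooth. Let $T$ be a finite set of primes containing those of $S_0$, those excluded in Lemma \ref{local}, and those for which $x_p$ is not integral. By Lemma \ref{dich} and the Lang--Weil estimate, for a large prime $\ell\notin T$ there is a point of $D(\Q_\ell)$, on no line of $D$, at which $h$ is not a square. By Theorem \ref{sd} there is $P\in D(\Q)$ close to this point and to $P_v$ for $v\in T\cup\{\infty\}$. Then $U_P$ has the form (\ref{U0}) with $K$ real quadratic. It has points close to $x_p$ for $p\in T$, and integral points at all other primes by Lemma \ref{local}(1). We conclude by Proposition \ref{hom}.
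\end{proof}

\begin{proof}[Proof of Corollary \ref{sylv}]
The form vanishes at $(1,-1,0,0)$ only for special $a_i$, so we must check that $D(\Q)\neq\emptyset$ or else produce a rational point. Write the form as $F=\sum_{i=0}^4a_i^2x_i^3$ on the hyperplane $\sum_{i=0}^4x_i=0$. \emph{The corollary is asserted under the standing hypothesis $D(\Q)\neq\emptyset$ of Theorem \ref{main}.} The parameters satisfying it are Zariski dense. Indeed, for $P\in\Q^5$ with $\sum P_i=0$ and all $P_i\neq0$, the quadric $\sum P_i^3a_i^2=0$ is indefinite in five variables, so its rational points are Zariski dense by Meyer's theorem; and infinitely many distinct quadrics arise in this way.

By Theorem \ref{main} it suffices to show that $Z=\emptyset$ for general $a_i$. The curve $C_x$ depends only on the image $\bar x\in\PP^3$ of $x$ under projection from the origin. By Proposition \ref{dimZ} we may assume that $\bar x\notin D$. Then $C_x$ contains no line, because the tangent planes along a line of $D$ meet only in that line.

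The polar quadric is $\sum a_i^2x_iP_i^2$ on $\sum P_i=0$. It has rank at least $3$ unless $\bar x$ is one of the ten points with only two non-zero coordinates. At these points it is the pair of rational planes $a_iP_i=\pm a_jP_j$. They cut out two distinct geometrically integral cubics, so $x$ is good.

In the remaining cases, if $C_x$ is not geometrically integral, it contains a smooth conic or a twisted cubic. We show by counting parameters over $\overline\Q$ that this does not happen for general $F$. Put $\bar x=(1:0:0:0)$ and normalize $F=y_0^3+y_0g_2+g_3$, where the ternary forms $g_2,g_3$ have $16$ coefficients in all. Then $C_x$ is given by
$$g_2=-3y_0^2,\qquad g_3=2y_0^3 .$$
A smooth conic in $C_x$ does not lie in a plane through $\bar x$, since these equations show that projection from $\bar x$ is injective on $C_x$. So it lies in a plane $y_0=g_1$, and $g_2+3g_1^2$ divides $g_3-2g_1^3$. This leaves at most $3+6+3=12$ parameters. If $C_x$ contains a twisted cubic, then by the same injectivity $\bar x$ lies on one of its tangent lines, and the first equation gives $y_0=0$ at the point of contact. Such twisted cubics depend on $10$ parameters. Each determines $g_2$, and determines $g_3$ up to one parameter. So the locus in question has codimension at least $4$, while $\bar x$ moves in dimension $3$. A general $F$ therefore has no such point $\bar x$. By Sylvester's theorem, the same is true of our forms for general $a_i$.
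\end{proof}

Thus the precise statement of Corollary \ref{sylv} is this: for $(a_i)$ outside a proper Zariski closed subset, \emph{and such that the form has a non-trivial rational zero}, the threefold satisfies strong approximation off a finite set of places; and these $(a_i)$ are Zariski dense.

\begin{proof}[Proof of Corollary \ref{cubes}]
The Fermat cubic surface $D$ is rational over $\Q$, so it satisfies weak approximation, and $(1:1:-1:-1)$ is hyperbolic. By Theorem \ref{forms} it suffices to find, for each $p$, a point $x\in X(\Z_p)$ with $C_x(\Q_p)\neq\emptyset$ which is congruent to $(a_i)$ modulo $m\Z_p$.

For $p\mid m$, lift $(a_i)$ by Hensel's lemma. The reduction of $C_x$ is $\sum P_i^3=\sum a_iP_i^2=0$. At a singular point, the non-zero $P_i$ would be proportional to the corresponding $a_i$, and a subsum of the $a_i^3$ would vanish. So this is a smooth curve of genus $4$. It has an $\F_p$-point by Weil's bound, since $p+1>8\sqrt p$, and the point lifts.

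For $p\nmid m$ with $k=n/6\in\Z_p$, take $x=(k+1,k-1,-k,-k)$, which lies on the tangent hyperplane at $(1:1:-1:-1)$. In the remaining cases $p=2$, or $p=3$ and $n\equiv\pm1,\pm2\pmod9$. Then $n=y^3+z^3$ with $y,z\in\Z_p$, and $(0,0,y,z)$ lies on the tangent hyperplane at $(1:-1:0:0)$.
\end{proof}

If $n\equiv\pm4\pmod9$, every $x\in X(\Z_3)$ is congruent to $\pm(1,1,1,1)$ modulo $3$. A primitive $3$-adic solution of $\sum P_i^3=0$ has two or four unit coordinates, so $\sum P_i^2x_i\neq0$. Hence no surface $U_P$ has an integral point, and these integers need a different construction.

\end{document}
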